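\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newcommand{\rk}{\mathrm k}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RG}{\mathrm G}
\newcommand{\RP}{\mathrm P}
\newcommand{\RN}{\mathrm N}
\newcommand{\RR}{\mathrm R}
\newcommand{\RH}{\mathrm H}
\newcommand{\RL}{\mathrm L}
\newcommand{\RB}{\mathrm B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wo}{\widehat\otimes}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{introtheorem}{Theorem}
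\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lem}[prp]{Lemma}

\title[Archimedean Rankin-Selberg periods]{Existence and uniqueness of archimedean Rankin-Selberg periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rk$ be an archimedean local field. We show that a pair of standard representations of $\GL_n(\rk)$ and $\GL_r(\rk)$, reducible or not, has exactly one Rankin-Selberg period up to scalars, and that the corresponding higher homology groups vanish. For $\rk=\C$, we determine all pairs of irreducible representations that have a non-zero period. The answer is a system of interlacing inequalities between the two Langlands parameters.
\end{abstract}
\maketitle

\section{Introduction}

Chen and Sun \cite{CS} proved that the Rankin-Selberg periods of a pair of irreducible representations form a space of dimension at most one. In this paper we compute this dimension for all standard representations over $\R$ and $\C$, and for all irreducible representations over $\C$. Throughout, $\rk$ is $\R$ or $\C$, $\RG_n:=\GL_n(\rk)$, $\nu:=|\det|_\rk$ and $\N:=\{0,1,2,\dots\}$.

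We work with Casselman-Wallach representations (\cite[Chapter 11]{Wa}), and write $\times$ for normalized induction from a block upper triangular subgroup. For an irreducible essentially square integrable representation $\delta$ of $\RG_d$ (so $d=1$, or $d=2$ and $\rk=\R$), let $e(\delta)$ be the real number for which $\nu^{-e(\delta)}\delta$ is unitarizable. A product $M=\delta_1\times\dots\times\delta_l$ with $e(\delta_1)\geq\dots\geq e(\delta_l)$ is called \emph{standard}. It has a unique maximal proper subrepresentation $\rad M$, and $M/\rad M$ occurs only once in $M$. Every irreducible representation is such a quotient, and the generic ones are themselves standard.

Let $n>r\geq0$. Fix a non-trivial unitary character $\psi$ of $\rk$. It defines the usual generic character of the upper triangular unipotent group $\RN_m\subset\RG_m$. Following \cite{CS}, put
\[
\RR_r:=\left\{\begin{bmatrix}g&u\\0&h\end{bmatrix}\in\RG_n \;\middle|\; g\in\RG_r,\ h\in\RN_{n-r},\ u\text{ has zero first column}\right\}.
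\]
Representations of $\RG_r$ are inflated to $\RR_r$. A \emph{generic character} of $\RR_r$ is the product of a character in $g$ and a generic unitary character in $h$. Conjugating by a diagonal matrix and twisting the representation of $\RG_r$, we can always reduce to
\[
\chi_0:=\nu(g)^{\frac{n-r-1}2}\,\psi(h).
\]

Let $M$ and $M'$ be representations of $\RG_n$ and $\RG_r$ which are products, in any order, of essentially square integrable representations. The Jacquet functionals for $\psi$ and $\psi^{-1}$ attach Whittaker functions $W_v$ and $W'_{v'}$ to $v\in M$ and $v'\in M'$. For $\re s$ large, put
\begin{equation}\label{rs}
\Psi(s,W_v,W'_{v'}):=\int_{\RN_r\backslash\RG_r}W_v\left(\begin{bmatrix}g&0\\0&1_{n-r}\end{bmatrix}\right)W'_{v'}(g)\,\nu(g)^{s-\frac{n-r}2}\,\mathrm dg.
\end{equation}
We recall two results of Jacquet and Shalika (see \cite[Theorems 2.1, 2.3 and 2.6]{Ja}).
\begin{itemize}
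\item[(J1)] The ratio $\Psi(s,W_v,W'_{v'})/\RL(s,M\times M')$ is entire in $s$ and continuous in $(v,v')$. Its value at $s=\frac12$ defines $\Lambda\in\Hom_{\RR_r}(M\wo M',\chi_0)$.
\item[(J2)] If $M$ and $M'$ are standard, then $\Lambda\neq0$.
\end{itemize}

In our first theorem, $\RH_i$ denotes Schwartz homology (\cite{YCS}).

\begin{introtheorem}\label{A}
Let $M$ and $M'$ be standard representations of $\GL_n(\rk)$ and $\GL_r(\rk)$, and let $\chi$ be a generic character of $\RR_r$. Then
\[
\RH_i(\RR_r,M\wo M'\otimes\chi^{-1})\cong\begin{cases}\C,&i=0,\\0,&i>0.\end{cases}
\]
In particular, $\dim\Hom_{\RR_r}(M\wo M',\chi)=1$.
\end{introtheorem}

Passing to quotients gives the archimedean theorem of \cite{CS}. For $r=n-1$ it gives the multiplicity one theorem of \cite{AG,SZ}, which our proof does not use. By (J2), every period of an irreducible pair, generic or not, comes from the integral \eqref{rs}. The order of the factors matters: $\nu^{-1/2}\times\nu^{1/2}=C^\infty(\mathbb P^1(\rk))$ has two independent $\RG_1$-invariant functionals, namely the evaluations at $0$ and $\infty$.

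The non-archimedean analog of Theorem \ref{A} is due to Chan \cite{Ch1}. Over $\R$ and $\C$, he proved multiplicity one for standard principal series in the equal rank model. Wu and Zhang \cite{WZ} proved the vanishing of the higher homology for irreducible generic representations when $r=n-1$. Our proof includes the equal rank model, so it extends both of these results.

It remains to decide when an irreducible pair has a non-zero period. Assume that $\rk=\C$. The irreducible representations $L(\cX)$ of $\RG_n$ are indexed by their Langlands parameters. These are the multisets $\cX$ of $n$ characters $z^a\bar z^b$ of $\C^\times$, where $a,b\in\C$ and $a-b\in\Z$. Given two parameters $\cX$ and $\cY$, define a partial order on $\cX\sqcup\cY$ by declaring $p\prec q$ if $q/p=z^a\bar z^b$ with
\[
\begin{cases}a,b\in1+\N,&\text{when $p$ and $q$ belong to the same parameter;}\\
a,b\in\frac12+\N,&\text{otherwise.}\end{cases}
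\]
Repeated characters count as distinct, incomparable elements. A subset $\Omega$ is \emph{convex} if it contains every element that lies between two of its elements. The \emph{width} $\mathrm w(A)$ of a finite poset $A$ is the least number of chains that cover it.

Let $V$ and $W$ be the complex vector spaces with bases $\cX$ and $\cY$. For $U,U'\in\{V,W\}$, let $\cN(U,U')\subset\Hom(U,U')$ be spanned by the matrix units $p\mapsto q$ with $p\prec q$. Define two maps on $\cN(V,W)\times\cN(W,V)$ by
\[
\mu_\cX(\phi,\phi'):=\phi'\phi\in\cN(V,V),\qquad \mu_\cY(\phi,\phi'):=\phi\phi'\in\cN(W,W).
\]

\begin{introtheorem}\label{B}
Let $\pi=L(\cX)$ and $\sigma=L(\cY)^\vee$ be arbitrary irreducible Casselman-Wallach representations of $\GL_n(\C)$ and $\GL_r(\C)$. The following are equivalent.
\begin{itemize}
\item[(a)] The space $\Hom_{\RR_r}(\pi\wo\sigma,\chi_0)$ is non-zero, and hence one dimensional.
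\item[(b)] For every convex subset $\Omega$ of $\cX\sqcup\cY$,
\[
-\mathrm w(\cY\cap\Omega)\ \leq\ |\cX\cap\Omega|-|\cY\cap\Omega|\ \leq\ \mathrm w(\cX\cap\Omega).
\]
\item[(c)] Both $\mu_\cX$ and $\mu_\cY$ are dominant, that is, have Zariski dense image.
\end{itemize}
\end{introtheorem}

Two special cases are classical. For generic representations, $\cX$ and $\cY$ are antichains and (b) always holds. For finite dimensional representations they are chains, and when $r=n-1$, (b) is Weyl's interlacing law. For representations of Arthur type and $r=n-1$, a criterion was conjectured in \cite{GGP}; for the archimedean case see Boisseau \cite{Bo} and C.~Chen and R.~Chen \cite{CC}. Over non-archimedean fields, Chan \cite{Ch2} found a criterion for all irreducible pairs in terms of derivatives, and Pattanayak \cite{Pa} gave an algorithm for it. We have not obtained an analog of Theorem \ref{B} for $\rk=\R$.

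We prove Theorem \ref{A} by removing the inducing factors one at a time. This strategy comes from \cite{MW,CSa,Ch1}, and related archimedean arguments appear in \cite{Xu,WZ}. The main step for Theorem \ref{B} is to deduce (a) from (c). For this we view families of zeta integrals as equivariant cohomology classes on a Bott-Samelson variety. The method is modelled on Soergel's description of Harish-Chandra bimodules \cite{So}, and is in the spirit of relative Langlands duality \cite{BZSV}. For Arthur parameters, pairs $(\phi,\phi')$ as in (c) already occur in \cite{GGP}.

\section{Proof of Theorem \ref{A}}\label{secA}

A representation of an almost linear Nash group will mean a smooth nuclear Fr\'echet representation of moderate growth. We write $\ind$ for Schwartz induction, normalized by half densities. The facts that we need are collected in Section \ref{secpre}.

Let $\RP_{l+1}=\RG_l\ltimes\rk^l\subset\RG_{l+1}$ be the group of matrices with last row $(0,\dots,0,1)$. For representations $\pi$ of $\RG_l$ and $X$ of $\RP_l$, put
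\[
J\pi:=\ind_{\RG_l}^{\RP_{l+1}}\pi,\qquad \Phi X:=\ind_{\RP_l\ltimes\rk^l}^{\RP_{l+1}}(X\otimes\psi^{-1}),
\]
where $\psi$ is applied to the last coordinate of $\rk^l$ (cf. \cite{BZ}). Then $(\Phi X)|_{\RG_l}=\ind_{\RP_l}^{\RG_l}X$ and $(J\pi)|_{\RG_l}=\pi\wo\omega_l$, where $\omega_l$ is the space of Schwartz half densities on $\rk^l$. If $\sigma$ is a representation of $\RG_m$ and $l\leq m+1$, put
\[
h_*(X;\sigma):=\RH_*(\RG_m,(\Phi^{m+1-l}X)\wo\sigma).
\]
For representations $\pi$ of $\RG_n$ and $\sigma$ of $\RG_m$, with $n,m\geq0$ arbitrary, define
\[
\RH_*(\pi,\sigma):=\begin{cases}h_*(J\pi;\sigma),&n\leq m,\\ h_*(J\sigma;\pi),&n\geq m.\end{cases}
\]
When $n=m$, both expressions equal $\RH_*(\RG_n,\pi\wo\sigma\wo\omega_n)$; this is the equal rank model. Thus $\RH_*(\pi,\sigma)=\RH_*(\sigma,\pi)$. When $n>m$, induction in stages and Shapiro's lemma give
\begin{equation}\label{shap}
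\RH_*(\pi,\sigma)=\RH_*\big(\RG_n,\pi\wo\ind_{\RR_m}^{\RG_n}(\sigma\otimes\psi^{-1})\big)=\RH_*(\RR_m,\pi\wo\sigma\otimes\chi_0^{-1}).
\end{equation}
Write $\RB(\pi,\sigma)$ for the space of continuous linear functionals on $\RH_0(\pi,\sigma)$.

From now on, $\pi$, $\pi'$ and $\sigma$ are Casselman-Wallach representations with infinitesimal characters. Let $\Inf(\pi)$ be the multiset of $n$ complex numbers that represents the infinitesimal character of $\pi$. If $\rk=\C$, we use only the holomorphic factor of the complexified Lie algebra, so that $\Inf(z^a\bar z^b)=\{a\}$. For $\delta$ irreducible and essentially square integrable, let $a(\delta)$ be the element of $\Inf(\delta)$ with the largest real part. The following result is proved in Section \ref{secrem}.

\begin{prp}\label{remove}
\textup{(a)} If $\Inf(\sigma)$ does not meet $-a(\delta)-\frac12-\N$, then
\[
\RH_*(\delta\times\pi',\sigma)\cong\RH_*(\pi',\sigma)\quad\text{and}\quad\RB(\delta\times\pi',\sigma)\cong\RB(\pi',\sigma).
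\]
\textup{(b)} Let $\rk=\C$, and let $\sigma$ be a quotient of a principal series $\eta_1\times\dots\times\eta_m$. Assume that no $(\delta\eta_j)^{-1}$ has the form $z^a\bar z^b$ with $a,b\in\frac12+\N$. Then $\RB(\delta\times\pi',\sigma)$ embeds in $\RB(\pi',\sigma)$.
\end{prp}

Let $\pi^\theta$ denote the twist of $\pi$ by $g\mapsto{}^tg^{-1}$. Then $(\pi_1\times\pi_2)^\theta\cong\pi_2^\theta\times\pi_1^\theta$, and $\pi^\theta\cong\pi^\vee$ if $\pi$ is irreducible. In particular, $\theta$ preserves the class of standard representations.

\begin{lem}\label{theta}
We have $\RH_*(\pi,\sigma)\cong\RH_*(\pi^\theta,\sigma^\theta)$, and likewise for $\RB$.
\end{lem}
\begin{proof}
If $|n-m|=1$, this is clear from \eqref{shap}. In general we may assume $n\geq m$. Form $\tilde\sigma:=\rho_1\times\dots\times\rho_{n+1-m}\times\sigma$, where $\rho_i=|\cdot|_\rk^{s_i}$. If the $s_i$ avoid a countable set, the standard intertwining operators (\cite[Chapter 10]{Wa}) give $\sigma^\theta\times\rho_i^{-1}\cong\rho_i^{-1}\times\sigma^\theta$, and Proposition \ref{remove}(a) applies to each $\rho_i^{\pm1}$. Hence
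\[
\RH_*(\pi,\sigma)\cong\RH_*(\pi,\tilde\sigma)\cong\RH_*(\pi^\theta,\tilde\sigma^\theta)\cong\RH_*(\pi^\theta,\sigma^\theta).
\]
The same argument applies to $\RB$.
\end{proof}

We also use the following consequence of Speh's irreducibility criterion (see \cite{SV,Mo}; for $\rk=\C$ it is a fact about $\GL_2(\C)$). One has $\delta\times\delta'\cong\delta'\times\delta$, unless $e(\delta)-e(\delta')$ and $\re(a(\delta)-a(\delta'))$ are both positive or both negative.

We now show, by induction on $n+m$, that $\RH_*(\pi,\sigma)$ is $\C$ in degree zero and vanishes in other degrees whenever $\pi$ and $\sigma$ are standard. This is trivial for $n=m=0$. If exactly one of $n$ and $m$ is zero, we may assume that it is $m$. If both are positive, put
\[
\alpha:=\max\re\Inf(\pi),\qquad\beta:=\min\re\Inf(\sigma).
\]
Replacing $(\pi,\sigma)$ by $(\sigma^\theta,\pi^\theta)$ changes the sign of $\alpha+\beta$. By Lemma \ref{theta}, we may therefore assume that $\alpha+\beta\geq0$.

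Let $\delta$ be a factor of $\pi$ for which $\re a(\delta)$ is maximal. It commutes with every factor to its left, so $\pi\cong\delta\times\pi'$ with $\pi'$ standard. The hypothesis of Proposition \ref{remove}(a) holds, since $m=0$ or $-\alpha-\frac12<\beta$. Thus $\RH_*(\pi,\sigma)\cong\RH_*(\pi',\sigma)$, which completes the induction. Since finite dimensional homology is Hausdorff, Theorem \ref{A} follows from \eqref{shap}.

\section{Proof of Theorem \ref{B}}\label{secB}

Let $\rk=\C$. We recall three classical facts (see \cite{Du}).
\begin{itemize}
\item Incomparable characters commute under $\times$. Hence $p_1\times\dots\times p_n$ is isomorphic to a standard representation if there is no $i<j$ with $p_i\prec p_j$.
\item For any numbering of $\cX=\{p_i=z^{a_i}\bar z^{b_i}\}$, the representation $L(\cX)$ is the unique composition factor of $p_1\times\dots\times p_n$ that contains the $\mathrm U(n)$-type of extremal weight $(a_i-b_i)_i$.
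\item If $\cX$ is a chain, then $L(\cX)$ is finite dimensional.
\end{itemize}

\begin{lem}\label{ab}
In Theorem \ref{B}, \textup{(a)} implies \textup{(b)}.
\end{lem}
\begin{proof}
Call a pair $(\cX,\cY)$, of any sizes, \emph{distinguished} if $\RB(L(\cX),L(\cY)^\vee)\neq0$. By the symmetry of $\RB$ and Lemma \ref{theta}, this property is preserved when the two parameters are exchanged, and when all characters are inverted.

Let $(\cX,\cY)$ be distinguished, and let $p\in\cX$ be maximal in $\cX\sqcup\cY$. Then $p\times L(\cX\setminus\{p\})$ is a non-zero quotient of the standard representation of $\cX$, so it maps onto $L(\cX)$. By Proposition \ref{remove}(b), the pair $(\cX\setminus\{p\},\cY)$ is distinguished. Using the two symmetries, we may delete any maximal or minimal element of $\cX\sqcup\cY$.

The complement of a proper convex subset always contains a maximal or a minimal element of the poset. Hence $(\cX\cap\Omega,\cY\cap\Omega)$ is distinguished for every convex $\Omega$. It remains to show that $n-m\leq\mathrm w(\cX)$ for a distinguished pair with $|\cX|=n>m=|\cY|$.

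Partition $\cX$ into $w=\mathrm w(\cX)$ chains $\cX_i$. By Frobenius reciprocity, the product $L(\cX_1)\times\dots\times L(\cX_w)$ contains the $\mathrm U(n)$-type mentioned above, so it has $L(\cX)$ as a subquotient. Depth, in the sense of \cite{AGS}, is additive under $\times$, does not increase on subquotients, and equals one for finite dimensional representations. So $L(\cX)$ has depth at most $w$.

By \cite[Theorem A, (3) and (4)]{AGS}, for $l>w$ the representation $L(\cX)$ has no non-zero functional that is $\psi$-equivariant under the last $l-1$ columns of $\RN_n$. A non-zero period gives such a functional with $l=n-m$. Therefore $n-m\leq w$.
\end{proof}

The next two propositions are proved in Sections \ref{seclin} and \ref{secsuf}.

\begin{prp}\label{linear}
In Theorem \ref{B}, \textup{(b)} implies \textup{(c)}.
\end{prp}

\begin{prp}\label{descent}
Let $M$ and $M'$ be the standard representations with quotients $L(\cX)$ and $L(\cY)^\vee$. If $\mu_\cX$ is dominant, then $\Lambda$ vanishes on $\rad M\otimes M'$. If $\mu_\cY$ is dominant, then $\Lambda$ vanishes on $M\otimes\rad M'$.
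\end{prp}

Under (c), Proposition \ref{descent} shows that $\Lambda$ descends to $\pi\wo\sigma$, and it is non-zero by (J2). So (c) implies (a). Together with Lemma \ref{ab} and Proposition \ref{linear}, this proves Theorem \ref{B}.

\section{Preliminaries on Schwartz homology}\label{secpre}

Let $H$ be an almost linear Nash group, with complexified Lie algebra $\mathfrak h$ and a maximal compact subgroup $K$. Put $\Delta_H:=|\det\mathrm{Ad}|$. We use the following results of \cite{YCS}.

Schwartz induction is exact, can be performed in stages, and commutes with tensoring by a representation of the larger group. The homology $\RH_*(H,X)$ is computed by the complex $(\wedge^\bullet(\mathfrak h/\mathfrak k)\otimes X)_K$. It is the space of coinvariants in degree zero, and it is Hausdorff when finite dimensional. If $H$ is a Nash subgroup of a unimodular group $G$, then Shapiro's lemma reads
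\[
\RH_*(G,\ind_H^GX)=\RH_*(H,X\otimes\Delta_H^{-1/2}).
\]

We say that $X$ is \emph{filtered by} representations $Q_i$ if it has closed subrepresentations $X=X_0\supset X_1\supset\cdots$ such that $X=\varprojlim X/X_i$ and $X_i/X_{i+1}\cong Q_i$. Finite filtrations are allowed. Completed tensor products preserve such filtrations.

Borel's lemma concerns the Schwartz sections of a bundle, modulo the Schwartz sections over the complement of a closed Nash submanifold. This quotient is filtered by the Schwartz sections, over the submanifold, of the bundle tensored with the symmetric powers of the complexified conormal bundle.

\begin{lem}\label{hom}
\textup{(a)} Let $X$ be filtered by the $Q_i$. If $\RH_*(H,Q_i)=0$ for all $i$, then $\RH_*(H,X)=0$. If $\Hom_H(Q_i,\C)=0$ for all $i$, then $\Hom_H(X,\C)=0$.

\textup{(b)} If $X'\subset X$ is closed and $\RH_*(H,X/X')=0$, then $\RH_*(H,X')\cong\RH_*(H,X)$ and $\Hom_H(X,\C)\cong\Hom_H(X',\C)$.

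\textup{(c)} If $\RH_*(\mathfrak a,X)=0$ for an ideal $\mathfrak a$ of $\mathfrak h$, then $\RH_*(H,X)=0$.
\end{lem}
\begin{proof}
A countable inverse limit of acyclic complexes under surjective maps is acyclic, and a continuous functional on $X$ factors through some $X/X_i$. This gives (a). Part (b) follows from the long exact sequence and the open mapping theorem.

In (c), the Hochschild-Serre spectral sequence gives $\RH_*(\mathfrak h,X)=0$. In the spectral sequence $\RH_p(\mathfrak h,\mathfrak k;X)\otimes\RH_q(\mathfrak k,\C)\Rightarrow\RH_{p+q}(\mathfrak h,X)$, a non-zero term with $q=0$ and minimal $p$ would survive. So the relative homology vanishes, and hence so does $\RH_*(H,X)$.
\end{proof}

\section{Proof of Proposition \ref{remove}}\label{secrem}

Let $\delta$ be a representation of $\RG_d$ as in the proposition, and put $a:=a(\delta)$. Let $\mathcal T$ consist of the representations
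\[
\nu^{1/2}\delta\otimes\mathrm S^j(\rk^d\otimes_\R\C),\qquad j\in\N,
\]
of $\RG_d$, together with the characters $|x|^{a+\frac12+j}\mathrm{sgn}(x)^\epsilon$ of $\RG_1$ ($j\in\N$, $\epsilon=0,1$) if $d=2$. Tensoring with a finite dimensional representation shifts an infinitesimal character by its weights. Hence
\begin{equation}\label{entry}
\Inf(\tau_0)\cap(a+\tfrac12+\N)\neq\emptyset\quad\text{for each composition factor $\tau_0$ of each $\tau\in\mathcal T$.}
\end{equation}

For representations $\tau$ of $\RG_e$ and $Y$ of $\RP_{l-e}$, let $\tau\times Y$ be the representation of $\RP_l$ induced from the inflation of $\tau\wo Y$ to the block upper triangular subgroup. Induction in stages gives
\begin{equation}\label{phiprod}
\Phi(\tau\times Y)=\tau\times\Phi Y,\qquad(\tau\times Y)|_{\RG_{l-1}}=\tau\times(Y|_{\RG_{l-e-1}}).
\end{equation}
The class of \emph{negligible} representations is the smallest class that contains all $\tau\times Y$ with $\tau\in\mathcal T$, and contains every representation filtered by its members.

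\begin{lem}\label{filt}
Let $\pi=\delta\times\pi'$ be a representation of $\RG_n$. There are closed embeddings
\[
\Phi(\pi|_{\RP_n})\hookrightarrow J\pi\qquad\text{and}\qquad\Phi^{d-1}J\pi'\hookrightarrow\pi|_{\RP_n}
\]
with negligible cokernels.
\end{lem}
\begin{proof}
The Fourier transform realizes $J\pi$ on the $\pi$-valued Schwartz half densities on the dual of $\rk^n$. Those which are flat at the origin form $\Phi(\pi|_{\RP_n})$. The quotient is filtered by the inflations of $\nu^{1/2}\pi\otimes\mathrm S^j(\rk^n\otimes_\R\C)$. Move the symmetric power inside the induction, and filter it by means of $\rk^d\subset\rk^n$. This shows that these representations are negligible, and gives the first embedding.

Now realize $\pi$ on the Grassmannian of $d$-planes in $\rk^n$. The planes contained in $\rk^{n-1}$ form a closed $\RP_n$-orbit (empty if $d=n$), and the others form an open orbit.

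At the point $\rk^d$ of the closed orbit, the conormal space is the standard representation of $\RG_d$. The half densities of the Grassmannian differ there from those of the orbit by the character $\nu^{1/2}$ of $\RG_d$. By Borel's lemma, the closed orbit contributes a negligible quotient.

The open orbit contains the span of the last $d$ basis vectors. Let $S\subset\RP_n$ be its stabilizer. This orbit contributes the subrepresentation
\begin{equation}\label{open}
\ind_S^{\RP_n}(\pi'\wo\delta|_{\RP_d}).
\end{equation}
If $d=1$, then $S=\RG_{n-1}$ and \eqref{open} is $J\pi'$, as required.

Let $d=2$. We claim that $\delta|_{\RP_2}$ contains $\Phi\C=\ind_{\RN_2}^{\RP_2}\psi^{-1}$, and that the quotient is an extension of two representations filtered by characters in $\mathcal T$. Write $\delta$ as the kernel of a surjection $\chi_1\times\chi_2\to F$, where $\Inf(\chi_1)=\{a\}$, $\Inf(\chi_2)=\{b\}$ and $\dim F=a-b$. By what we have proved,
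\[
\Phi\C\subset J\chi_2\subset(\chi_1\times\chi_2)|_{\RP_2}.
\]
The two successive quotients are filtered by the characters $\nu^{1/2}\chi_2x^j$ and $\nu^{1/2}\chi_1x^j$ respectively, with $j\in\N$. The weights of $\RG_1$ in $F$ are the $\nu^{1/2}\chi_2x^j$ with $j<a-b$, so $J\chi_2$ maps onto $F$. This map kills $\Phi\C$, on which a generator of the Lie algebra of $\RN_2$ acts invertibly. Its kernel is therefore the $(a-b)$-th step of the filtration of $J\chi_2$. The claim follows.

The group $S$ consists of the matrices on the left below, where $g\in\RG_{n-2}$:
\[
\begin{bmatrix}g&0&0\\y&t&z\\0&0&1\end{bmatrix},\qquad\qquad\begin{bmatrix}g&0&x\\0&1&z\\0&0&1\end{bmatrix}.
\]
The subrepresentation $\Phi\C$ contributes to \eqref{open} the induction of $\pi'(g)\psi(z)^{-1}$ from the subgroup $t=1$. The representation $\Phi J\pi'$ is induced by the same formula from the group on the right. These two subgroups correspond to the two polarizations of the Heisenberg group with coordinates $(x,y,z)$, so a Fourier transform identifies the two inductions.

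Finally, a character $\tau(t)$ in $\mathcal T$ contributes $\tau\times J\pi'$, as one sees by moving the $(n-1)$-th coordinate to the first place. Induction from $S$ preserves filtrations, since it is naturally a topological direct summand of the tensor product with the Schwartz space of $\RP_n$. So the cokernel is negligible.
\end{proof}

\begin{lem}\label{van}
Let $X$ be a negligible representation of $\RP_l$, where $l\leq m+1$. Under the hypothesis of Proposition \ref{remove}\textup{(a)}, we have $h_*(X;\sigma)=0$. Under that of \textup{(b)}, the space $h_0(X;\sigma)$ has no non-zero continuous functional.
\end{lem}
\begin{proof}
By Shapiro's lemma, $h_*(X;\sigma)$ is the homology of a fixed group with coefficients in a twist of $X\wo\sigma$. By Lemma \ref{hom}(a) and \eqref{phiprod}, it therefore suffices to consider
\[
\RH_*(\RG_m,(\tau\times Y)\wo\sigma)=\RH_*(Q,Z),\qquad Z:=\tau\wo Y\wo\sigma\otimes\Delta_Q^{-1/2}.
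\]
Here $\tau\in\mathcal T$ is a representation of $\RG_e$, $Y$ is a representation of $\RG_{m-e}$, and $Q=(\RG_e\times\RG_{m-e})U$ is the standard parabolic subgroup.

(a) The Lie algebra $\mathfrak g_e$ has two commuting actions on $\RH_q(\mathfrak u,Z)$, one through $\tau$ and one through $\sigma\otimes\Delta_Q^{-1/2}$. The Casselman-Osborne lemma \cite{CO} holds for arbitrary $\mathfrak g_m$-modules. It shows that the second action has finitely many generalized infinitesimal characters, each given by a sub-multiset of $\Inf(\sigma)$. By \eqref{entry}, none of them is dual to a generalized infinitesimal character of $\tau$. Wigner's lemma gives $\RH_*(\mathfrak g_e,\RH_q(\mathfrak u,Z))=0$ for the diagonal action. Hence $\RH_*(\mathfrak g_e\oplus\mathfrak u,Z)=0$, and Lemma \ref{hom}(c) applies.

(b) Here $e=1$, and we may take $\tau=\nu^{1/2}\delta z^i\bar z^{i'}$ with $i,i'\in\N$. A non-zero $Q$-invariant functional on $Z$ gives a non-zero $U$-invariant functional on $\sigma$, which transforms under $\RG_1$ by $\tau^{-1}\Delta_Q^{1/2}$. Apply Casselman's subrepresentation theorem to the $\mathfrak u$-coinvariants of the Harish-Chandra module of $\sigma$. By Frobenius reciprocity and the Casselman-Wallach theorem, we get a non-zero homomorphism
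\[
\eta_1\times\dots\times\eta_m\to\eta_1'\times\dots\times\eta_m',\qquad\eta_1'=\tau^{-1}.
\]
By Bruhat theory (Borel's lemma and Shapiro's lemma on the Bruhat cells), $(\eta'_j)_j$ is a permutation of $(\eta_j)_j$, multiplied by a weight of the diagonal torus in the symmetric algebra of $\mathrm{Lie}(\RN_m)\otimes_\R\C$. Thus $\tau^{-1}=\eta_jz^c\bar z^{c'}$ for some $j$ and some $c,c'\in\N$. This contradicts the hypothesis.
\end{proof}

We now prove Proposition \ref{remove}. Let $\pi=\delta\times\pi'$, and assume first that $n\leq m+1$. By definition and \eqref{shap},
\[
\RH_*(\pi,\sigma)=\begin{cases}h_*(J\pi;\sigma),&n\leq m,\\h_*(\pi|_{\RP_n};\sigma),&n=m+1,\end{cases}\qquad\RH_*(\pi',\sigma)=h_*(J\pi';\sigma).
\]
Moreover $h_*(\Phi X;\sigma)=h_*(X;\sigma)$ whenever both sides are defined. So both parts follow from Lemmas \ref{filt}, \ref{van} and \ref{hom}(b).

If $n>m+1$, form the representation $\tilde\sigma:=\rho_1\times\dots\times\rho_{n-1-m}\times\sigma$ of $\RG_{n-1}$, where $\rho_i=|\cdot|_\rk^{s_i}$. When the $s_i$ avoid a countable set, $\tilde\sigma$ inherits the hypothesis on $\sigma$, and the case of (a) already proved gives
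\[
\RH_*(\pi,\tilde\sigma)\cong\RH_*(\pi,\sigma),\qquad\RH_*(\pi',\tilde\sigma)\cong\RH_*(\pi',\sigma),
\]
and likewise for $\RB$. For the second isomorphism, note that $n-1\leq(n-d)+1$. The proposition is known for $(\pi,\tilde\sigma)$, so it follows for $(\pi,\sigma)$.

\section{Proof of Proposition \ref{linear}}\label{seclin}

Assume (b) of Theorem \ref{B}.

\begin{lem}\label{rank}
For generic $(\phi,\phi')$, every submatrix of $\phi'\phi$ has the largest rank that this submatrix attains on $\cN(V,V)$.
\end{lem}
\begin{proof}
Fix a set $I\subset\cX$ of columns and a set $I'\subset\cX$ of rows. Form a graph with three disjoint layers $I$, $\cY$ and $I'$, and with edges from each layer to the next given by $\prec$. Let $\varrho$ be the maximal number of vertex-disjoint paths from $I$ to $I'$. Taking for $\phi$ and $\phi'$ the $0$-$1$ matrices of such paths, we see that the submatrix of a generic $\phi'\phi$ has rank at least $\varrho$.

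By Menger's theorem, some set $I_0\sqcup\cY_0\sqcup I_0'$ of $\varrho$ vertices meets every path. The set
\[
\Omega:=\{\omega\mid p\preceq\omega\preceq p'\text{ for some }p\in I\setminus I_0,\ p'\in I'\setminus I'_0\}
\]
is convex, and $\cY\cap\Omega\subset\cY_0$. Let $\xi\in\cN(V,V)$ have a non-zero minor of size $l$, with columns in $I\setminus I_0$ and rows in $I'\setminus I_0'$. A non-zero term of this minor gives $l$ relations $p\prec p'$ in $\cX\cap\Omega$, with distinct $p$ and distinct $p'$. They link $\cX\cap\Omega$ into $|\cX\cap\Omega|-l$ chains. Hence
\[
l\leq|\cX\cap\Omega|-\mathrm w(\cX\cap\Omega)\leq|\cY\cap\Omega|\leq|\cY_0|.
\]
So the submatrix of $\xi$ has rank at most $|I_0|+|\cY_0|+|I_0'|=\varrho$.
\end{proof}

\begin{lem}\label{switch}
If $\mu_\cY$ is dominant, then so is $\mu_\cX$.
\end{lem}
\begin{proof}
Both maps split according to the connected components of the poset. We may therefore assume that it is connected. After a twist, the pairs $(a,b)$ lie in $\Z^2$ for $\cX$ and in $(\frac12+\Z)^2$ for $\cY$.

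Consider the hereditary category of finite dimensional graded $\C[x]$-modules, where $\deg x=-1$. Its indecomposable objects are the segments $[i,j]$, which have one basis vector in each degree from $i$ to $j$. The spaces $\Hom([i,j],B)$ and $\Ext^1([i,j],B)$ are the kernel and the cokernel of
\begin{equation}\label{seg}
x^{j-i+1}:B_j\to B_{i-1}.
\end{equation}
Let $A\mapsto A^-$ be the shift with $[i,j]^-=[i-1,j-1]$. Auslander-Reiten duality (see \cite{Ha}) gives a natural isomorphism $\Ext^1(A,B)\cong\Hom(B,A^-)^*$.

For a large integer $N$, put
\[
A:=\bigoplus_{z^a\bar z^b\in\cX}[a-N,b+N],\qquad B:=\bigoplus_{z^a\bar z^b\in\cY}[a-\tfrac12-N,b-\tfrac12+N].
\]
Then, compatibly with composition,
\begin{gather*}
\Hom(A,B)=\cN(V,W),\qquad\Hom(B,A^-)=\cN(W,V),\\
\Hom(A,A^-)=\cN(V,V),\qquad\Hom(B,B^-)=\cN(W,W).
\end{gather*}
Fix a generic $(\phi,\phi')$. The differential of $\mu_\cY$ is surjective at this point. By duality, this means that
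\begin{equation}\label{inj}
s\in\Ext^1(B,B),\quad s\phi=0,\quad\phi's=0\qquad\Longrightarrow\qquad s=0.
\end{equation}

In the bounded derived category, complete $\phi$ to an exact triangle
\[
B[-1]\xrightarrow{\ \partial\ }C\xrightarrow{\ \epsilon\ }A\xrightarrow{\ \phi\ }B.
\]
The object $C$ is a direct sum of shifts of segments. By \eqref{seg}, the map $\Hom(C,A)\to\Hom(C,A^-)$ induced by $\xi\in\cN(V,V)$ is a direct sum of submatrices of $\xi$. By Lemma \ref{rank}, its rank is maximal at $\xi=\phi'\phi$.

In a vector space of linear maps, every member sends the kernel of a member of maximal rank into the image of that member. Since $\phi'\phi\epsilon=0$, it follows that for each $\xi$ there is $\epsilon':C\to A$ with $\xi\epsilon=\phi'\phi\epsilon'$.

The class $s:=\phi\epsilon'\partial$ satisfies $s\phi=0$ and $\phi's=\xi\epsilon\partial=0$. So $s=0$ by \eqref{inj}, and hence $\phi\epsilon'=\beta\epsilon$ for some $\beta:A\to B$. Then $(\xi-\phi'\beta)\epsilon=0$, so $\xi=\phi'\beta+\beta'\phi$ for some $\beta':B\to A^-$. Thus the differential of $\mu_\cX$ is surjective at $(\phi,\phi')$.
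\end{proof}

We prove Proposition \ref{linear} by induction on $|\cX|+|\cY|$, allowing parameters of any sizes. Let $p$ be a maximal element of $\cX\sqcup\cY$. By symmetry we may assume that $p\in\cX$. Its complement is convex, so $(\cX\setminus\{p\},\cY)$ satisfies (b). By induction, $\mu_\cY$ is already dominant on the pairs $(\phi,\phi')$ whose entries involving $p$ are zero. Lemma \ref{switch} completes the proof.

\section{Proof of Proposition \ref{descent}}\label{secsuf}

We prove the first assertion. The argument does not depend on which of the two groups in \eqref{rs} is larger. Exchanging $M$ and $M'$ replaces $(\cX,\cY)$ by $(\cY^{-1},\cX^{-1})$ and $\mu_\cX$ by the transpose of $\mu_\cY$, so it proves the second assertion too. We may assume that $\cN(V,V)\neq0$, since otherwise $M$ is irreducible.

Put $K:=\mathrm U(n)$, and fix an irreducible $K$-subspace of $\rad M$. It suffices to show that $\Lambda$ kills its tensor product with $M'$. Twisting $M$ by $\det^l$ and $M'$ by $\det^{-l}$ changes neither the poset nor the integrals. Taking $l$ large, we may assume that our subspace is the image of a $K$-homomorphism
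\[
\iota:F\to M,\qquad F:=(\C^n)^{\otimes d},
\]
where $\C^n$ is the holomorphic standard representation, with basis $\epsilon_1,\dots,\epsilon_n$.

Write $\cX=\{p_i=z^{a_i}\bar z^{b_i}\}$ and $\cY=\{q_j=z^{a'_j}\bar z^{b'_j}\}$, and number $\cX$ so that
\begin{equation}\label{order}
\re b_1\geq\dots\geq\re b_n,\qquad a_j-a_i\in\N\ \text{ if $i<j$ and $b_i=b_j$.}
\end{equation}
Let $(t,u)$ vary in a small ball around $0$ in $\C^n\times\C^r$. For $c\in b+\Z^n$, let $I_t(c)$ be the product of the characters $z^{c_i}\bar z^{b_i}\nu^{t_i}$, in the order $i=1,\dots,n$. By \eqref{order}, each $I_t(c)$ is isomorphic to a standard representation. Put
\[
M_t:=I_t(a),\qquad X_t:=I_t(b)\otimes F,
\]
so that $M_0\cong M$. Let $M'_u$ be obtained from $M'$ by replacing each $q_j^{-1}$ with $q_j^{-1}\nu^{u_j}$.

All families are realized in the compact picture, and holomorphy is tested on $K$-finite vectors. We call $t$ \emph{regular} if its coordinates are distinct. The numbers $b_i+t_i$ are then distinct modulo $\Z$.

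\begin{lem}\label{g}
There is a holomorphic family of homomorphisms $g_t:X_t\to M_t$ such that $\iota(F)\subset g_0(X_0)\subset\rad M$.
\end{lem}
\begin{proof}
Let $\bar{\mathfrak g}$ be the antiholomorphic factor of the complexified Lie algebra. It is a complement to $\mathfrak k$ and acts trivially on $F$. By \cite{Ko1}, $\mathrm U(\bar{\mathfrak g})$ is the tensor product of its center with a $K$-stable subspace $\mathcal H$ which has the same $K$-multiplicities as $I_t(b)$.

The spherical vector $1$ generates the standard representation $I_t(b)$. So $h\mapsto h.1$ is a bijection from $\mathcal H$ onto the $K$-finite vectors. Consequently, the annihilator of $1$ is generated by $\mathfrak k$ and the kernel of the infinitesimal character of $\bar{\mathfrak g}$. These also annihilate $\iota$, viewed as a vector of $M_t\otimes F^*$. Hence
\[
g_t(h.1\otimes f):=h.\iota(f),\qquad h\in\mathcal H,\ f\in F,
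\]
defines a homomorphism of Harish-Chandra modules. It is holomorphic in $t$, extends to the Casselman-Wallach globalizations, and has image generated by $\iota(F)$.
\end{proof}

Let $E_{ij}$ be the matrix units in the holomorphic factor of the Lie algebra. For any representation $X$, the operator
\[
x:=\frac{n-1}2+\sum_{i,j}E_{ij}\otimes E_{ji}
\]
is an endomorphism of $X\otimes\C^n$. The $d$ factors of $F$ thus give commuting endomorphisms $x_1,\dots,x_d$ of $X_t$. For regular $t$, we have $I_t(c)\otimes\C^n=\bigoplus_iI_t(c+\epsilon_i)$, and a comparison of Casimir eigenvalues shows that $x$ acts on the $i$-th summand by $c_i+t_i$. Therefore
\begin{equation}\label{dec}
X_t=\bigoplus_eX_{t,e},\qquad X_{t,e}\cong I_t(a(e)),\qquad a(e):=b+\epsilon_{e_1}+\dots+\epsilon_{e_d},
\end{equation}
where $e$ runs through the words in $\{1,\dots,n\}^d$. The operator $x_j$ acts on $X_{t,e}$ by
\begin{equation}\label{eig}
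x_j(e)=b_{e_j}+\#\{i<j\mid e_i=e_j\}+t_{e_j}.
\end{equation}

Let $\ell_t$ be the tensor product of the Jacquet functional of $I_t(b)$ with $(\epsilon_n^*)^{\otimes d}$. The next lemma is a variant of Kostant's results on tensor products in \cite{Ko2}.

\begin{lem}\label{wh}
For every $t$, the functionals $\ell_t\circ x_1^{i_1}\cdots x_d^{i_d}$, with $0\leq i_j<n$, form a basis of the space of Whittaker functionals on $X_t$.
\end{lem}
\begin{proof}
Let $\lambda=\sum_{j\geq l}\lambda_j\otimes\epsilon_j^*$ be a Whittaker functional on $X\otimes\C^n$. Then $\lambda_l$ is a Whittaker functional on $X$. For $i<l$, the equivariance of $\lambda$ gives
\[
\lambda(x(v\otimes\epsilon_i))=\sum_{j\geq l}\lambda(E_{ij}v\otimes\epsilon_j)=\sum_{j\geq l}\mathrm d\psi(E_{ij})\lambda_j(v).
\]
So if $l>1$, the expansion of $\lambda\circ x$ begins with a non-zero multiple of $\lambda_l\otimes\epsilon_{l-1}^*$. Hence, as $\ell$ runs through a basis for $X$, the functionals $(\ell\otimes\epsilon_n^*)\circ x^i$ with $0\leq i<n$ form a basis for $X\otimes\C^n$. The Whittaker functionals of a principal series are the multiples of the Jacquet functional, so the lemma follows by induction on $d$.
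\end{proof}

We next realize the algebra generated by the $x_j$ as a cohomology ring. For $c\in b+\Z^n$, define a filtration $\cF^c$ of $V$ by
\[
\cF^c_\lambda:=\mathrm{span}\{p_i\mid c_i\in\lambda+\N\},\qquad\lambda\in\C.
\]
Decompose $V$ according to the classes of the $b_i$ modulo $\Z$. Let $\mathsf G\subset\GL(V)$ be the group that preserves each summand, and let $\mathsf B$ be its upper triangular subgroup. By \eqref{order}, $\mathsf B$ fixes $\cF^b$. The orbits $\mathsf G\cF^c$ are partial flag varieties, with Schubert cells $C_c:=\mathsf B\cF^c$. Write $c'\geq c$ if $c'-c$ is a sum of roots $\epsilon_i-\epsilon_j$ with $i<j$. Then $\cF^{c'}\in\overline{C_c}$ implies $c'\geq c$.

Let $Y$ be the variety of sequences of filtrations
\[
\cF^b=\cF^{(0)},\ \cF^{(1)},\ \dots,\ \cF^{(d)},
\]
in which the $j$-th step enlarges one space $\cF^{(j-1)}_{\lambda_j+1}$ by a line $\mathcal L_j\subset\cF^{(j-1)}_{\lambda_j}/\cF^{(j-1)}_{\lambda_j+1}$. Its connected components are indexed by $(\lambda_1,\dots,\lambda_d)$, and each is a tower of projective bundles. Let $\varpi$ be the $\mathsf B$-equivariant map that sends a sequence to $\cF^{(d)}$.

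Let $\mathsf T$ be the diagonal torus of $\GL(V)\times\GL(W)$, acting with weight $t_i$ on $p_i$ and $-u_j$ on $q_j$. Its fixed points in $Y$ are indexed by the words $e$, and $\varpi(e)=\cF^{a(e)}$. Let $\cO$ be the local ring of holomorphic germs in $(t,u)$ at $0$, with maximal ideal $\fm$. Restriction to the fixed points gives an embedding
\[
\cA:=\RH^*_{\mathsf T}(Y)\otimes_{\C[t,u]}\cO\hookrightarrow\prod_e\cO,\qquad\alpha\mapsto(\alpha(e))_e.
\]
The module $\cA$ is free of rank $n^d$, and $\cA/\fm\cA=\RH^*(Y)$. The pairing $\int_Y\alpha\beta$ is perfect, and
\begin{equation}\label{loc}
\int_Y\alpha=\sum_e\frac{\alpha(e)}{\mathrm{eu}_e},
\end{equation}
where the Euler class $\mathrm{eu}_e$ of the tangent space is a product of forms $t_i-t_j$.

The class $\lambda_j+c_1(\mathcal L_j)$ takes the value \eqref{eig} at $e$, so we call it $x_j$. These classes generate $\RH^*(Y)$, since their constant terms separate the components. By Nakayama's lemma they generate $\cA$. A polynomial relation among them holds on $X_t$ for regular $t$, and hence for all $t$ near $0$. Thus $\cA$ acts on the family $X_t$ near $0$. By Lemma \ref{wh} and a dimension count,
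\begin{equation}\label{faith}
\ell_0\circ\alpha=0\quad\Longleftrightarrow\quad\alpha\in\fm\cA.
\end{equation}

A regular dominant cocharacter decomposes $Y$ into affine cells $Y_e\ni e$ (\cite{BB}), with $\varpi(Y_e)\subset C_{a(e)}$. The classes $[\overline{Y_e}]$ form a basis of $\cA$.

\begin{lem}\label{gamma}
Let $\ell^M_t$ be the Jacquet functional of $M_t$. There is $\gamma\in\cA$ such that $\ell^M_t\circ g_t=\ell_t\circ\gamma$. If $a(e)\neq a$, then $\gamma(e)=0$. If $a(e)=a$, then $\gamma\cdot[\overline{Y_e}]\in\fm\cA$.
\end{lem}
\begin{proof}
The existence of $\gamma$ follows from Lemma \ref{wh} and Cramer's rule. For regular $t$, the same lemma shows that $\ell_t$ is non-zero on each $X_{t,e}$. If $a(e)\neq a$, then $g_t$ kills $X_{t,e}$, because the infinitesimal characters differ. So $\gamma(e)=0$.

The representation $X_t$ is induced from a twist of the restriction of $F$ to the Borel subgroup. The tensors $\epsilon_{e_1}\otimes\dots\otimes\epsilon_{e_d}$ with $a(e)\geq a$, and those with $a(e)>a$, span subspaces stable under this subgroup. They induce subrepresentations $X_t^{\geq}\supset X_t^{>}$, whose underlying spaces do not depend on $t$. The quotient $X_t^\geq/X_t^>$ is a direct sum of copies of $M_t$. For regular $t$, the two subrepresentations are the corresponding partial sums in \eqref{dec}.

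Let $a(e)=a$ and $\alpha:=[\overline{Y_e}]$. Then $\alpha(e')=0$ unless $a(e')\geq a$. So
\[
\alpha X_t\subset X_t^\geq\qquad\text{and}\qquad g_t(X_t^>)=0
\]
for regular $t$, and by continuity also for $t=0$. On each copy of $M$ in $X_0^\geq/X_0^>$, the map $g_0$ induces a homomorphism $M\to\rad M$. This is zero, since $M/\rad M$ does not occur in $\rad M$. Hence $g_0\circ\alpha=0$, and \eqref{faith} gives $\gamma\alpha\in\fm\cA$.
\end{proof}

We now turn to the zeta integrals. Put
\[
\mathcal E:=\{(i,j)\mid b_j'-b_i\in\tfrac12+\N\},\qquad\mathcal E_c:=\{(i,j)\in\mathcal E\mid a_j'-c_i\in\tfrac12+\N\},
\]
and
\[
D:=\prod_{(i,j)\in\mathcal E}(t_i+u_j),\qquad D_c:=\prod_{(i,j)\in\mathcal E\setminus\mathcal E_c}(t_i+u_j).
\]
Fix a $K$-finite vector $v\in X_0$ and a $\mathrm U(r)$-finite vector $v'\in M'$, and extend them constantly in $(t,u)$.

\begin{lem}\label{zeta}
There are $\zeta\in\cA$ and a unit $\varepsilon\in\cO$ such that $D_{a(e)}$ divides $\zeta(e)$ for every $e$, and
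\[
\frac{\Psi(\frac12,W_{g_tv},W'_{v'})}{\RL(\frac12,M_t\times M'_u)}=\frac{\varepsilon}{D_a}\int_Y\gamma\zeta
\]
at all $(t,u)$ near $0$ where $D\neq0$.
\end{lem}
\begin{proof}
For a polynomial $\alpha$ in the $x_j$, let $Z(\alpha;s,t,u)$ be the integral \eqref{rs} at $\frac12+s$, formed with $g\mapsto\ell_t(g.\alpha v)$ and the Whittaker function of $v'\in M_u'$. The first function is a finite sum of Whittaker functions of $I_t(b)$ multiplied by polynomials in $g$. The usual majorizations are locally uniform in the parameters (\cite[Sections 3 and 5]{Ja}). They show that $Z(\alpha)$ is holomorphic in $(s,t,u)$ for $\re s$ large.

For regular $t$, \eqref{dec} gives $Z(\alpha)=\sum_e\alpha(e)Z_e$, where $Z_e$ is a Rankin-Selberg integral for $I_t(a(e))$ and $M'_u$. Up to an exponential, the L-factor of $I_t(c)\times M_u'$ at $\frac12+s$ is
\[
L_c:=\prod_{i,j}\Gamma\big(\tfrac12+s+t_i+u_j+\max(c_i-a_j',\,b_i-b_j')\big).
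\]
The maximum makes sense because its two arguments differ by an integer. Put
\[
L_*:=\prod_{i,j}\Gamma(\tfrac12+s+t_i+u_j+b_i-b_j').
\]
Then $L_c/L_*$ is a polynomial. At $s=0$, we have $L_c/L_*=D_c$ and $1/L_*=D$, up to units of $\cO$.

By (J1), $Z(\alpha)/L_*$ is entire in $s$ for regular $t$. By Hartogs' lemma, it is holomorphic in $(s,t,u)$ away from the hyperplanes $t_i=t_j$. Each of these hyperplanes meets the region where $\re s$ is large, so the singularities along them are removable.

Now set $s=0$. We obtain an $\cO$-linear map $\cA\to\cO$, $\alpha\mapsto D\,Z(\alpha)$. By duality it equals $\int_Y\alpha\zeta$ for some $\zeta\in\cA$. By \eqref{loc}, $\zeta(e)=\mathrm{eu}_e\,D\,Z_e$ for regular $t$. Since $Z_e/L_{a(e)}$ is entire in $s$, the germ $\zeta(e)$ vanishes at the points of $\{D_{a(e)}=0\}$ where $t$ is regular. The factors of $D_{a(e)}$ are distinct linear forms, so $D_{a(e)}$ divides $\zeta(e)$. Taking $\alpha=\gamma$ gives the formula.
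\end{proof}

The divisibility in Lemma \ref{zeta} is a support condition. Define filtrations $\mathcal G^{a'}$ and $\mathcal G^{b'}$ of $W$ in the same way as $\cF^c$, and put
\begin{align*}
E&:=\{\phi\in\Hom(V,W)\mid\phi(\cF^b_\lambda)\subset\mathcal G^{b'}_{\lambda+1/2}\text{ for all }\lambda\},\\
E_\cF&:=\{\phi\in E\mid\phi(\cF_\lambda)\subset\mathcal G^{a'}_{\lambda+1/2}\text{ for all }\lambda\}.
\end{align*}
The matrix units $p_i\mapsto q_j$ indexed by $\mathcal E$ span $E$, and those indexed by $\mathcal E_c$ span $E_c:=E_{\cF^c}$. Thus $E/E_c$ has Euler class $\pm D_c$, and $E_a=\cN(V,W)$. Since $\mathsf B$ preserves $E$, the spaces $E_{\varpi(y)}$ form a vector bundle over each cell $Y_e$. Let
\[
\kappa_e\in\RH_{\mathsf T}^*(Y\times E)=\RH^*_{\mathsf T}(Y)
\]
be the class of the closure of this bundle in $Y\times E$.

\begin{lem}\label{span}
The class $\zeta$ is an $\cO$-linear combination of the $\kappa_e$.
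\end{lem}
\begin{proof}
Order the words so that every initial segment gives an open union of cells. Both $[\overline{Y_e}]$ and $\kappa_e$ vanish at the words that precede $e$. Their values at $e$ are $n_e$ and $\pm n_eD_{a(e)}$, where $n_e$ is a product of forms $t_i-t_j$. Moreover, $D_{a(e')}$ divides $\kappa_e(e')$ for every $e'$, because the restriction of $\kappa_e$ to $\{e'\}\times E$ is supported on $E_{a(e')}$.

Let $e$ be the first word with $\zeta(e)\neq0$. Expanding $\zeta$ in the basis of cell closures shows that $n_e$ divides $\zeta(e)$. Since $n_e$ and $D_{a(e)}$ are coprime, subtracting a multiple of $\kappa_e$ makes $\zeta(e)$ zero. This preserves the divisibility conditions, so we may continue with the next word.
\end{proof}

The dominance of $\mu_\cX$ enters only in the following lemma.

\begin{lem}\label{key}
Let $\kappa$ be one of the classes $\kappa_{e'}$. There is an element
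\[
\alpha\in\fm\cA+\sum_{a(e)=a}\C\,[\overline{Y_e}]
\]
such that $\kappa(e)=D_a\,\alpha(e)$ whenever $a(e)=a$.
\end{lem}
\begin{proof}
\emph{Step 1: a slice.} Let $\mathsf N$ be the unipotent subgroup of $\mathsf G$ whose Lie algebra is spanned by the matrix units $p_i\mapsto p_j$ with $a_i-a_j\in1+\N$. Then $U:=\mathsf N\cF^a\cong\mathsf N$ is open in the flag variety. It is the attracting set of $\cF^a$ for a suitable regular cocharacter.

By \eqref{order}, the lower triangular part of $\mathsf N$ is $1+S$, where $S$ is spanned by the units $p_i\mapsto p_j$ with $p_j\prec p_i$. The trace form identifies $S^*$ with $\cN(V,V)$. Embed $S$ in $U$ by $s\mapsto(1+s)\cF^a$, and write $Y_U$ and $Y_S$ for the inverse images under $\varpi$. The action of $\mathsf N\cap\mathsf B\cong C_a$ gives
\begin{equation}\label{prod}
U\cong C_a\times S,\qquad Y_U\cong C_a\times Y_S.
\end{equation}
In particular $Y_S$ is smooth.

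Write $E=E_a\oplus E'$, where $E'$ is spanned by the remaining matrix units, and let $\mathrm{pr}:E\to E_a$ be the projection. The set of $\cF\in U$ with $E_\cF\cap E'\neq0$ is closed and $\mathsf T$-stable, and it does not contain $\cF^a$. So it is empty. Hence, over $U$, the cycle defining $\kappa$ is the graph of an equivariant map $\Sigma\to E'$, where $\Sigma$ is a closed subvariety of $Y_U\times E_a$. Scaling this map to zero gives
\begin{equation}\label{kap}
\kappa|_{Y_U}=\pm D_a\,\kappa',\qquad\kappa':=[\Sigma]\in\RH^*_{\mathsf T}(Y_U\times E_a)=\RH^*_{\mathsf T}(Y_U).
\end{equation}
Let $\bar\kappa$ be the image of $\kappa'$ in $\RH^*(Y_U)=\RH^*(Y_S)$.

\emph{Step 2: $\bar\kappa$ vanishes off a hypersurface.} Let $\phi\in\cN(V,W)$ and $\phi'\in\cN(W,V)$. For $s\in S$ near $0$, there is a unique $\phi_1(s)\in E'$ such that the entries of $(\phi+\phi_1(s))(1+s)$ indexed by $\mathcal E\setminus\mathcal E_a$ vanish. It is holomorphic in $s$, and $\phi_1(0)=0$. Put
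\[
f(s):=\tr\big(\phi'(\phi+\phi_1(s))(1+s)\big).
\]
The form $\beta\mapsto\tr(\phi'\beta)$ on $\Hom(V,W)$ involves only the entries with $q_j\prec p_i$. So it vanishes on $E$, which gives
\[
f(0)=0,\qquad\mathrm df(0)=\phi'\phi\in S^*.
\]
This form also vanishes on every $\beta$ such that $\beta(\cF^a_\lambda)\subset\mathcal G^{a'}_{\lambda+1/2}$ for all $\lambda$. Hence $f(s)=0$ whenever $\phi\in\mathrm{pr}(E_{(1+s)\cF^a})$. Over the set $\{f\neq0\}$, the section $y\mapsto(y,\phi)$ therefore misses $\Sigma$. It follows that $\bar\kappa$ restricts to zero on $\varpi^{-1}\{f\neq0\}$.

\emph{Step 3: $\bar\kappa$ vanishes off the central fibre.} Apply the decomposition theorem \cite{BBD} to $\varpi:Y_S\to S$. It gives
\[
\mathrm R\varpi_*\C\cong\mathcal K\oplus\bigoplus_j\mathcal P_j[n_j],
\]
where $\mathcal K$ is supported at $0$, and the $\mathcal P_j$ are simple perverse sheaves that are not supported at $0$. Since a cocharacter contracts $S$ to $0$, the global cohomology of each summand equals its stalk at $0$.

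The components of the characteristic varieties of the $\mathcal P_j$, other than $\mathrm T_0^*S$, meet $\mathrm T_0^*S=S^*$ in a proper closed subvariety. As $\mu_\cX$ is dominant, we can choose $(\phi,\phi')$ so that $\mathrm df(0)$ avoids this subvariety. Near $0$, the perverse sheaf of vanishing cycles of $\mathcal P_j$ along $f$ is then supported at $0$ (see \cite[Sections 8.6 and 10.3]{KS}). It is therefore concentrated in degree zero.

By the vanishing cycle triangle, the map from the stalk $\mathcal H^i(\mathcal P_j)_0$ to the cohomology of $\mathcal P_j$ on the Milnor fibre of $f$ is injective for $i\neq0$. For $i=0$ the stalk vanishes, by the support condition for $\mathcal P_j$. Step 2 now shows that $\bar\kappa$ has zero component in every $\mathcal P_j$. So $\bar\kappa$ vanishes over $S\setminus\{0\}$.

\emph{Step 4: extension to $Y$.} By Step 3 and \eqref{prod}, the class $\bar\kappa\in\RH^*(Y_U)$ comes from the Borel-Moore homology of $\varpi^{-1}(C_a)=\bigsqcup_{a(e)=a}Y_e$. It is thus the restriction of a linear combination of the classes $[\overline{Y_e}]$ with $a(e)=a$.

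The open set $Y_U$ is a union of affine cells for the cocharacter of Step 1, so $\RH^*(Y)\to\RH^*(Y_U)$ is surjective. By the Leray-Hirsch theorem, $\RH^*_{\mathsf T}(Y)\to\RH^*_{\mathsf T}(Y_U)$ is surjective too, and the kernel of $\RH_{\mathsf T}^*(Y_U)\to\RH^*(Y_U)$ is generated by the $t_i$ and $u_j$. Hence $\pm\kappa'$ is the restriction of a class $\alpha$ of the stated form. The lemma follows from \eqref{kap}.
\end{proof}

We can now finish the proof. Let $\kappa$ and $\alpha$ be as in Lemma \ref{key}. By \eqref{loc} and Lemma \ref{gamma},
\[
\frac1{D_a}\int_Y\gamma\kappa=\int_Y\gamma\alpha\in\fm.
\]
By Lemma \ref{span}, the right hand side of the formula in Lemma \ref{zeta} therefore belongs to $\fm$. Restrict that formula to $t=0$ and $u=(s,\dots,s)$, and let $s$ tend to $0$. This gives $\Lambda(g_0v\otimes v')=0$. Since $v$ and $v'$ were arbitrary, Lemma \ref{g} and the continuity of $\Lambda$ show that $\Lambda$ vanishes on $\iota(F)\otimes M'$. This proves Proposition \ref{descent}.

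\end{document}
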